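\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Integrability of semiclassical measures]{Semiclassical integrable systems on the torus: higher integrability of position densities and Strichartz estimates without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anantharaman, Fermanian-Kammerer and Maci\`a proved that, for a Hamiltonian $H(hD)$ on $\T^d$ with definite Hessian, semiclassical measures at time scales of order at least $1/h$ are absolutely continuous in position. We show that, locally in frequency, the densities belong to $L^q$ for some $q>1+1/d$, in every dimension $d\ge2$. For $d=2$ we obtain every $q<2$, which is optimal.

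These statements follow from Strichartz estimates with no loss of derivatives. In particular, Bourgain's conjecture on subcritical periodic Strichartz estimates holds in dimension two, and holds up to an exponent larger than $2(d+1)/d$ in every dimension. We deduce uniform $L^p$ bounds for toral eigenfunctions and the integrability conjecture of Burq and Zhu, which yields observability from measurable sets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The equation and its time scales}
Let $\T^d=(\R/2\pi\Z)^d$ and $H\in C^\infty(\R^d;\R)$. Let $\mathbf V_h(t)$ be a strongly measurable family of self-adjoint operators on $L^2(\T^d)$, bounded uniformly in $t\in\R$ and $h\in(0,1]$. We write $S_h^tu$ for the solution of
\begin{equation}\label{e:eq}
ih\partial_t\psi=\big(H(hD_x)+h^2\mathbf V_h(t)\big)\psi,\qquad \psi|_{t=0}=u .
\end{equation}
We ask how much of the density $|S_h^tu|^2$ can lie on a small set, once time is averaged over a window of length $\tau_h\to\infty$. The answer depends on the size of $h\tau_h$ and on the closed set
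\[
C_H=\{\xi\in\R^d:\ d^2H(\xi)\text{ is not definite}\}.
\]

\subsection{Semiclassical measures}
Following \cite{AFM}, denote by $\widetilde{\mathcal M}(\tau)$ the set of families of positive measures $\mu(t,\cdot)$ on $\T^d\times\R^d$ such that, for some $h\to0$ and some $L^2$-normalised data $u_h$,
\[
\int\theta(t)\big\langle S_h^{\tau_ht}u_h,\operatorname{Op}_h(a)S_h^{\tau_ht}u_h\big\rangle\,dt\longrightarrow\int\theta(t)\int a\,d\mu(t,\cdot)\,dt
\]
for all $\theta\in L^1(\R)$ and $a\in C_c^\infty(\T^d\times\R^d)$.

The main theorem of \cite{AFM} (Theorem 1.3 there) identifies $1/h$ as a threshold. Below it, the position marginal of $\mu$ can be singular. At and above it, this marginal has an $L^1$ density if $C_H=\emptyset$.

\subsection{Results on the integrability of semiclassical measures}
Our main result improves the second of these statements.

\begin{theorem}\label{t:main}
For each $d\ge2$ there is an exponent $q_d>1+1/d$, depending only on $d$, with the following property. Let $q=q_d$, or let $d=2$ and $1\le q<2$. Assume $\liminf h\tau_h>0$, let $\mu\in\widetilde{\mathcal M}(\tau)$, and let $K\subset\R^d\setminus C_H$ be compact.

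(1) One has $\int_K\mu(t,dx,d\xi)=f(t,x)\,dx$ with $f\in L^q_{\rm loc}(\R\times\T^d)$.

(2) If $h\tau_h\to\infty$, then $f\in L^\infty(\R;L^q(\T^d))$.

\noindent The bounds on $f$ do not depend on $\mu$. If $H$ is a definite quadratic form, one may take $K=\R^d$.
\end{theorem}

Absolute continuity for $H=|\xi|^2$ goes back to Bourgain \cite{B97}; see also \cite{AM,Bu}. Square integrability of the densities was known in some low-dimensional situations: for $d=1$ \cite{Z}, for $d=2$ and $H=|\xi|^2$ away from $\xi=0$, and for limits of Laplace eigenfunctions when $d\le4$ \cite{AJM,J}. In higher dimensions these papers place the Fourier coefficients in a space $\ell^r$ with $r>2$, which gives no integrability.

The examples of \cite{AFM} show that neither the condition on $\tau_h$ nor the condition on the Hessian can simply be dropped. The next example limits the exponent.

\begin{example}\label{ex}
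Take $H=|\xi|^2$, $\mathbf V_h=0$, $\tau_h=1/h$, and data $u_h=u$ independent of $h$. Then $\mu=|e^{it\Delta}u|^2dx\otimes\delta_0$. By the closed graph theorem, conclusion (1) forces $\|e^{it\Delta}u\|_{L^{2q}([0,1]\times\T^d)}\le C\|u\|_{L^2}$. This fails for $q>1+2/d$, as Dirichlet kernels show, and for $d=q=2$ \cite{TT}. So the range in Theorem~\ref{t:main} is optimal when $d=2$.
\end{example}

\subsection{Uniform estimates}
Theorem~\ref{t:main} rests on estimates that hold before passing to the limit.

\begin{theorem}\label{t:unif}
Let $d\ge2$ and $p=2q_d>2(d+1)/d$.

(1) Let $\chi$ be a bounded function with compact support in $\R^d\setminus C_H$. For all $h\in(0,1]$ and all intervals $I$ with $|I|\ge1/h$,
\[
\frac1{|I|}\int_I\|\chi(hD)S_h^tu\|_{L^p(\T^d)}^p\,dt\le C\|u\|_{L^2}^p .
\]

(2) If $H$ is a definite quadratic form, then
\begin{equation}\label{e:str}
\|e^{-itH(D)}u\|_{L^p([0,1]\times\T^d)}\le C\|u\|_{L^2}.
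\end{equation}
When $d=2$, \eqref{e:str} holds for every $p<4$.
\end{theorem}

Bourgain \cite{B93} conjectured \eqref{e:str} for the Laplacian and all $p<2(d+2)/d$. For $d=1$, Zygmund \cite{Z} had obtained $p=4$, and Deng, Fan, Guo, Guo and Luo \cite{DFGGL} recently proved the full conjecture; see also \cite{LY,Pa} for related work on the parabola.

For $d\ge2$ and frequencies of size $N$, the estimate is known with a loss $N^\epsilon$, by Bourgain \cite{B13} for $p\le2(d+1)/d$ and by Bourgain and Demeter \cite{BD} for $p\le2(d+2)/d$. On the square torus $\T^2$, Herr and Kwak \cite{HK} found the sharp logarithmic loss at $p=4$, and Lewko \cite{Le} gave a conditional route to $p=3$ without loss. To our knowledge, \eqref{e:str} was not known for any $p>2$ when $d\ge2$. Even the uniform integrability of $|e^{it\Delta}u|^2$ is posed as a conjecture by Burq and Zhu \cite{BZ}.

For $d\ge3$ we do not reach the conjectured range $q<1+2/d$, and we have not computed $q_d$. For $d=1$, the argument of Section~\ref{s:proofs} and \cite{DFGGL} give Theorem~\ref{t:main} for every $q<3$.

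\subsection{Application to eigenfunctions and observability}

\begin{corollary}\label{c:eig}
Let $d\ge3$ and $p=2q_{d-1}>2d/(d-1)$. Every eigenfunction $f$ of the Laplacian on $\T^d$ satisfies $\|f\|_{L^p}\le C_d\|f\|_{L^2}$.
\end{corollary}

Estimate \eqref{e:str} proves the integrability conjecture of \cite{BZ}. Combined with the observability criterion of that preprint, which is recalled in Section~\ref{s:proofs}, it gives their Conjecture 1.1 for $d\ge2$; the case $d=1$ is proved there.

\begin{corollary}\label{c:obs}
Let $d\ge2$, let $V\in L^\infty(\T^d)$ be real, and let $U\subset\R\times\T^d$ have positive measure. Then $\|u\|_{L^2(\T^d)}\le C\|e^{it(\Delta-V)}u\|_{L^2(U)}$ for all $u\in L^2(\T^d)$.
\end{corollary}

\subsection{Organisation of the paper}
Section~\ref{s:waves} introduces a best constant $A$, which we have to bound. If $A$ is large, we build one solution at a time until we have $d+1$ solutions with transversal velocities that are large on a common set. This iteration, in Section~\ref{s:iter}, is modelled on the successive microlocalisations of \cite{AM,AFM} and on the multilinear reduction of \cite{BG}. It ends in a contradiction through a heat flow computation of the type used in \cite{CLL,BCT}.

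The iteration needs two tools. Section~\ref{s:shrink} derives from decoupling a variant of the weighted form of refined decoupling \cite{GIOW,CIW}. Section~\ref{s:stop} decomposes a density by a stopping time, using the orthogonality behind the high--low method \cite{GMW} and a flatness count reminiscent of Jones's $\beta$-numbers. Cutting frequencies according to their number rather than their size is also the point of view of \cite{CDW}.

Section~\ref{s:two} reaches the optimal range for $d=2$ by polynomial partitioning \cite{GK}. Section~\ref{s:proofs} proves the statements of this introduction.

\section{Waves and densities}\label{s:waves}

\subsection{The reduced statement}
Let $\mathbf T$ be a flat torus of dimension $d\ge2$ with its Haar probability measure. We assume that its frequency lattice $\mathcal Z\subset\R^d$ is $1$-separated. Put $X=\R\times\mathbf T$. Functions on $X$ are identified with periodic functions on $\R^{1+d}$, and $\|\cdot\|_r$ is the norm of $L^r(X)$. In Sections~\ref{s:waves}--\ref{s:two}, $(\tau,\zeta)$ denotes the variable dual to $(t,x)$.

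Let $N\ge1$, and let $E$ be a real $C^3$ function on $\{|\xi|\le N\}$ with
\begin{equation}\label{e:hyp}
\tfrac12I\le d^2E\le2I,\qquad|d^3E|\le1/N .
\end{equation}
Write $v=\nabla E$. Fix a function $\varpi(t)\asymp(1+|t|)^{-2}$ with $\|\varpi\|_{L^2}=1$ and spectrum in $[-1,1]$. A \emph{wave} is a function
\[
u(t,x)=\varpi(t-t_0)\sum_{\xi\in\mathcal Z,\ |\xi|\le N}c_\xi\,e^{i(\xi\cdot x-tE(\xi))}.
\]
Its \emph{frequencies} are the $\xi$ with $c_\xi\ne0$, and $\|u\|_2^2=\sum|c_\xi|^2$.

A \emph{pure density over $\Omega$} is a function $|u|^2$, where $u$ is a wave with $\|u\|_2=1$ and frequencies in $\Omega$. A \emph{density over $\Omega$} is an average of these with respect to a probability measure. Densities over $\Omega$ are stable under translations, hence under convolution with probability measures.

Throughout, $1+1/d\le q<d/(d-1)$, so that $q<2$ and $q<q_*:=1+2/d$. Set
\[
A=\sup\{\|F\|_q:\ F\text{ a density}\}<\infty .
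\]
Unless stated otherwise, constants are independent of $\mathbf T$, $N$, $E$ and locally uniform in $q$.

\begin{theorem}\label{t:red}
(1) There are $q_d>1+1/d$ and $C_d$ such that $A\le C_d$ when $q=q_d$.

(2) If $d=2$, $E=|\xi|^2/2$ and $q<2$, then $A$ is bounded in terms of $q$ and of an upper bound for $\diam\mathbf T$.
\end{theorem}

\subsection{Elementary tools}
Since $q\le2$, we have $G^{q-1}F\le\min(F,G)^{q-1}\max(F,G)$ for $F,G\ge0$. Hence
\begin{equation}\label{e:pair}
\int G^{q-1}F\le\|\min(F,G)\|_q^{q-1}\,(\|F\|_q+\|G\|_q).
\end{equation}

Let $\kappa_r$ be the probability density on $\R^d$ proportional to $(1+r|x|)^{-d-1}$. It acts by convolution in $x$, and $\kappa_r*\kappa_r\le C\kappa_r$. If $m$ is a bump function at scale $r$, with any centre, the Cauchy--Schwarz inequality gives $|m(D)u|^2\le C\kappa_r*|u|^2$. In particular, if the spatial spectrum of $u$ lies within $Cr$ of $\xi$, then
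\begin{equation}\label{e:bern}
|u|^2+r^{-2}|(D-\xi)u|^2\le C\kappa_r*|u|^2 .
\end{equation}

Fix a smooth $\phi\ge0$, positive exactly on $\{|y|<2\}$, with $\int\phi^2=1$. Put $u^{\omega,r}=r^{-d/2}\phi((\omega-D)/r)u$. Then
\begin{equation}\label{e:meas}
\int_{\R^d}|u^{\omega,r}|^2\,d\omega=\Gamma(D/r)|u|^2,\qquad\Gamma(\zeta)=\int\phi(y)\phi(y+\zeta)\,dy .
\end{equation}
Here $\Gamma(0)=1$ and $\Gamma>0$ exactly on $\{|\zeta|<4\}$. The operator $\Gamma(D)$ is convolution with an even probability density that is positive near $0$.

We use Mikhlin's theorem and transference in the following form. A symbol that is smooth and homogeneous of degree zero in some linear coordinates on the $(\tau,\zeta)$-space, or on the $\zeta$-space, is a multiplier of $L^r(X)$ for $1<r<\infty$. Its norm does not depend on the choice of coordinates. All such symbols are set to $0$ on $\{\zeta=0\}$. Fix a smooth $\vartheta$ with values in $[0,1]$, equal to $1$ on $[-4,4]$ and supported in $[-5,5]$, and set
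\[
\Pi_{\xi,r}(\tau,\zeta)=\vartheta\Big(\frac{\tau+v(\xi)\cdot\zeta}{r|\zeta|}\Big).
\]

Let $F$ be a pure density over $\Omega$, with $\xi\in\Omega$ and $\diam\Omega\le r$. Let $\bar F=\varpi(t-t_0)^2$ be its mean in $x$. On the spectrum of $F-\bar F$ we have $1\le|\zeta|\le r$ and $|\tau+v(\xi)\cdot\zeta|\le2r|\zeta|+2\le4r|\zeta|$. Therefore
\begin{equation}\label{e:transp}
F-\bar F=\Pi_{\xi,r}F,\qquad(\partial_t+v(\xi)\cdot\nabla_x)(F-\bar F)=r\dv_x\mathbf g,\qquad\|\mathbf g\|_q\le CA .
\end{equation}
Here $\mathbf g$ is obtained from $F$ by the multiplier $\Pi_{\xi,r}\,(\tau+v(\xi)\cdot\zeta)\,\zeta/(r|\zeta|^2)$.

\begin{lemma}\label{l:orth}
Let $\Pi$ be a random multiplier with $|\Pi|\le C$, uniformly bounded on $L^r(X)$ for each $r\in(1,2]$. Suppose that $\mathbb P(\Pi(\tau,\zeta)\ne0)\le\rho$ for every $(\tau,\zeta)$. Then, for $0<a<1/q'$ and every random function $f$,
\[
\|\E\,\Pi f\|_q\le C_a\,\rho^a\,(\E\|f\|_q^q)^{1/q}.
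\]
\end{lemma}

\begin{proof}
The operator $f\mapsto\E\,\Pi f$ is bounded from $L^r(\mathbb P\otimes X)$ to $L^r(X)$. For $r=2$ its norm is at most $C\rho^{1/2}$, by the Plancherel and Cauchy--Schwarz inequalities. Interpolate with $r$ close to $1$.
\end{proof}

\section{Shrinking the frequency sets}\label{s:shrink}

We use the decoupling theorem \cite[Theorem 1.1]{BD} in the following standard form. Let $Q$ be a quadratic form with Hessian between $\frac12I$ and $2I$, and let $\xi_\theta$ be $M^{-1}$-separated points of a fixed ball. Suppose that $f_\theta$ has spectrum in $\{|\xi-\xi_\theta|\le CM^{-1},\ |\tau+Q(\xi)|\le CM^{-2}\}$. Then, in the norm of $L^{2q_*}(\R^{1+d})$,
\begin{equation}\label{e:BD}
\Big\|\sum f_\theta\Big\|^2\le C_\epsilon M^\epsilon\sum\|f_\theta\|^2 .
\end{equation}

For $0\le w\in L^{q'}(X)$, let $\langle w\rangle_\Omega$ be the supremum of $\int wF$ over densities $F$ over $\Omega$. Define $s\in(0,1)$ by $1/q_*'=s+(1-s)/q'$.

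\begin{lemma}\label{l:shrink}
For $K\ge1$ and $\epsilon>0$,
\[
\langle w\rangle_\Omega\le C_\epsilon K^\epsilon(A\|w\|_{q'})^{1-s}\max\big\{\langle w\rangle_{\Omega'}^s:\ \Omega'\subset\Omega,\ \diam\Omega'\le\diam\Omega/K\big\}.
\]
\end{lemma}

\begin{proof}
Let $r=\diam\Omega\le2N$. We may assume $r\ge K$. Indeed, if $0<r<K$, the case $K=r$ produces sets with boundedly many elements, and the Cauchy--Schwarz inequality reduces these to single points.

Fix an integer $n\ge4$, and put $M=\lceil(\sqrt dK)^{1/n}\rceil$ and $r_j=rM^{-j}$. Constants may depend on $n$, and $r_n\ge c$. Enclose $\Omega$ in a cube of side $r_0$ and subdivide it successively into cubes of side $r_j$, $j\le n$. Let $u$ be a normalised wave with frequencies in $\Omega$. For each cube $\theta$ that meets $\Omega$, let $u_\theta$ be the part of $u$ with frequencies in $\theta$, and choose $\xi_\theta\in\theta\cap\Omega$.

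Let $\theta$ have side $r_j$, with $2\le j\le n-2$. On $\theta\cap\Omega$, the function $E$ agrees with its quadratic Taylor polynomial at $\xi_\theta$ up to $Cr_j^3/N\le Cr_{j+1}^2$. Let $\varphi$ be a fixed Schwartz function with compact spectrum, written in the variables
\[
\big(r_{j+1}^2t,\ r_{j+2}(x-tv(\xi_\theta))\big).
\]
Let $\cK^\theta$ be the probability density proportional to $|\varphi|^{2q_*}$. After parabolic rescaling, \eqref{e:BD} applies to the product of $u_\theta$ with any reflected translate of $\varphi$. It gives, at every point,
\begin{equation}\label{e:locdec}
(\cK^\theta*|u_\theta|^{2q_*})^{1/q_*}\le CM^{1/n}\sum_{\theta'\text{ child of }\theta}(\cK^\theta*|u_{\theta'}|^{2q_*})^{1/q_*}.
\end{equation}
For $j\in\{0,1,n-1\}$ we take $\cK^\theta=\delta_0$, and \eqref{e:locdec} holds with constant $M^d$. By Minkowski's inequality, \eqref{e:locdec} remains true when $\cK^\theta$ is replaced by $\cK^\theta*\cK$, for any probability measure $\cK$.

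Consider the functional
\[
\mathcal N(f,\cK)=\int_X(\cK*|f|^{2q_*})^{1/q_*}(\cK*w^{q_*'})^{1/q_*'} .
\]
H\"older's inequality gives $\mathcal N(f,\cK)\le\mathcal N(f,\cK'*\cK)$ for every probability measure $\cK'$. Alternating this with \eqref{e:locdec}, we get
\[
\int w|u|^2=\mathcal N(u,\delta_0)\le CM^{3d+1}\sum_{\theta\text{ of side }r_n}\mathcal N(u_\theta,\cK_\theta),
\]
where $\cK_\theta$ is the convolution of the kernels attached to the ancestors of $\theta$.

For such $\theta$ and $y=(t,x)$, put $|y|_\theta=r_n^2|t|+r_n|x-tv(\xi_\theta)|$. Every moment of $|y|_\theta$ with respect to $\cK_\theta$ is bounded, because $r_n\le r_{j+2}$ at each nontrivial step. The spectrum of $u_\theta$ lies in a translate of a fixed multiple of the box dual to $\{|y|_\theta\le1\}$. Hence
\[
|u_\theta(z-y)|^2\le C(1+|y|_\theta)^{d+2}\,(\pi_\theta*|u_\theta|^2)(z),
\]
where $\pi_\theta$ is the probability density proportional to $(1+|y|_\theta)^{-d-2}$. Thus $(\cK_\theta*|u_\theta|^{2q_*})^{1/q_*}\le C\|u_\theta\|_2^2F_\theta$ for a density $F_\theta$ over $\theta\cap\Omega$. Two applications of H\"older's inequality now give
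\[
\int F_\theta\,(\cK_\theta*w^{q_*'})^{1/q_*'}\le\Big(\int F_\theta\,(\cK_\theta*w)\Big)^s(A\|w\|_{q'})^{1-s}\le\langle w\rangle_{\theta\cap\Omega}^s(A\|w\|_{q'})^{1-s}.
\]
Sum over $\theta$ and take $n>(3d+1)/\epsilon$.
\end{proof}

\begin{corollary}\label{c:shrink}
Let $F_0,\dots,F_k$, $k\le d$, be densities over $\Omega_0,\dots,\Omega_k$ with $\|\min_iF_i\|_q\ge\eta A$. For $K\ge1$ and $\epsilon>0$ there are pure densities $F_i'$ over sets $\Omega_i'\subset\Omega_i$ such that
\[
\diam\Omega_i'\le\diam\Omega_i/K,\qquad\|\min_iF_i'\|_q\ge c(\eta,\epsilon)K^{-\epsilon}A .
\]
\end{corollary}

\begin{proof}
The weight $w=(\min_iF_i)^{q-1}$ satisfies $\|w\|_{q'}\le A^{q-1}$ and $\langle w\rangle_{\Omega_0}\ge\eta^qA^q$. Lemma~\ref{l:shrink} gives a pure density $F_0'$ over a smaller set with $\int wF_0'\ge c_\epsilon(K^{-\epsilon}\eta^q)^{1/s}A^q$. By \eqref{e:pair},
\[
\|\min(F_0',F_1,\dots,F_k)\|_q\ge c_\epsilon(K^{-\epsilon}\eta^q)^{1/(s(q-1))}A .
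\]
Repeat for the other indices, and rename $\epsilon$.
\end{proof}

\section{A stopping time decomposition}\label{s:stop}

The next result splits the oscillations of a density in a given direction into two parts. One is small. The other consists of interferences between separated waves, and its total weight is bounded however many scales it involves.

\begin{proposition}\label{p:stop}
Let $e$ be a unit vector, and let $\chi$ be smooth, homogeneous of degree zero and supported in $\{|\zeta/|\zeta|-e|\le1/100\}$. Let $F=|u|^2$ be a pure density over $\Omega$, and let $\Lambda\ge1$. Then
\[
\chi(D)F=b+\sum_{j=0}^J\Psi_j(D)\,\E\sum_{(u',u'')\in\mathcal P_j}u'\,\overline{u''}.
\]
Here the functions $\Psi_j(2^j\cdot)$ are supported in $\{\frac12\le|\zeta|\le2\}$ and bounded in $C^\infty$, and $\mathcal P_j$ is a random finite family of pairs of nonzero waves with frequencies in $\Omega$. Moreover:
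\begin{enumerate}
\item[(i)] $\|b\|_q\le C\Lambda^{-1/(2q')}A$;
\item[(ii)] if $(u',u'')\in\mathcal P_j$ and $\xi',\xi''$ are frequencies of $u',u''$, then $|v(\xi')-v(\xi'')|\le5\cdot2^j$ and $(v(\xi')-v(\xi''))\cdot e\ge2^j/5$;
\item[(iii)] $\E\sum_{\mathcal P_j}(|u'|^2+|u''|^2)\le C\kappa_{2^j}*F$;
\item[(iv)] $\sum_j\E\sum_{\mathcal P_j}\min(\|u'\|_2^2,\|u''\|_2^2)\le\Lambda$.
\end{enumerate}
The constants depend only on $d$, $q$ and the seminorms of $\chi$.
\end{proposition}

\begin{proof}
\emph{A random localisation.} Choose $J$ with $2^J\ge2N$ and set $u_{J+1}=u$. Given $u_{j+1}$, draw $\omega\in\R^d$ with probability density $\|u_{j+1}^{\omega,2^j}\|_2^2$, and let $u_j$ be the normalisation of $u_{j+1}^{\omega,2^j}$. The frequencies of $u_j$ are among those of $u_{j+1}$ and form a set of diameter at most $2^{j+2}$. Let $m_j=\sum|c_\xi|^2\delta_\xi$ be the frequency distribution of $u_j$. Then $\E m_j=m_{J+1}$.

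By \eqref{e:meas}, the conditional expectation of $|u_j|^2$ given the past is $\Gamma(2^{-j}D)|u_{j+1}|^2$. Put $\Gamma_j(\zeta)=\prod_{i=j}^J\Gamma(2^{-i}\zeta)$ and $\Gamma_{J+1}=1$. The functions $\Gamma_j(2^j\cdot)$, $j\le J$, are bounded in $C_c^\infty$ and bounded below on $\{|\zeta|\le2\}$. In particular,
\begin{equation}\label{e:Ej}
\E|u_j|^2=\Gamma_j(D)F\le C\kappa_{2^j}*F .
\end{equation}
For $|\zeta|\le2^{j+1}$, the Fourier coefficient at $\zeta$ of $\Gamma_i(D)^{-1}|u_i|^2$ is a martingale as $i$ decreases from $J+1$ to $j$.

\emph{The pairs.} Let $\psi$ be smooth, equal to $1$ on $\{|\zeta|\le1\}$ and supported in $\{|\zeta|<2\}$. Put $\psi_j=\psi(2^{-j}\cdot)-\psi(2^{1-j}\cdot)$. Take a smooth partition of unity $(\phi_\theta)$ adapted to a grid at scale $2^j$, with supports of diameter at most $2^j/1000$. Let $\mathcal Q_j$ be the family of pairs of nonzero waves $(\phi_{\theta'}(D)u_j,\phi_{\theta''}(D)u_j)$ such that $\operatorname{supp}\phi_{\theta'}-\operatorname{supp}\phi_{\theta''}$ meets $\operatorname{supp}\chi\psi_j$. It has boundedly many elements, and
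\[
(\chi\psi_j)(D)|u_j|^2=(\chi\psi_j)(D)\sum_{\mathcal Q_j}u'\,\overline{u''}.
\]
For frequencies $\xi',\xi''$ of such a pair, $\xi'-\xi''$ has length between $0.49\cdot2^j$ and $2.01\cdot2^j$, and its direction is within $1/50$ of $e$. By \eqref{e:hyp}, the pair satisfies (ii), even with $e$ replaced by any unit vector within $1/100$ of $e$.

\emph{Stopping.} Put $\beta_j=\sum_{\mathcal Q_j}\min(\|u'\|_2^2,\|u''\|_2^2)$. Let $T$ be the largest $j\ge0$ with $\sum_{i=j}^J\beta_i>\Lambda$, and let $T=-1$ if there is none. Set $\mathcal P_j=\mathcal Q_j$ if $j>T$, and $\mathcal P_j=\emptyset$ otherwise. Then (iv) holds, and (iii) follows from \eqref{e:Ej}.

On the support of $\psi_j$, stop the martingale at $\max(j,T)$. Summing over $j$ gives the decomposition, with $\Psi_j=\chi\psi_j/\Gamma_j$ and
\[
b=\E\big[\mathbf 1_{T\ge0}\,\chi(D)f\big],\qquad f=\psi(2^{-T}D)\,\Gamma_T(D)^{-1}|u_T|^2,\qquad\|f\|_q\le CA .
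\]

\emph{Proof of (i).} Let $\xi$ be the first frequency of $u_T$ in a fixed ordering of $\mathcal Z$. By \eqref{e:transp}, $b=\E\,\Pi f$ with $\Pi=\mathbf 1_{T\ge0}\,\chi\,\Pi_{\xi,2^{T+2}}$. Fix $(\tau,\zeta)$ with $\chi(\zeta)\ne0$, and put $\ell(\xi')=(\tau+v(\xi')\cdot\zeta)/|\zeta|$. This function is $2$-Lipschitz.

Suppose that $\Pi(\tau,\zeta)\ne0$. Then $|\ell(\xi)|\le20\cdot2^T$, so $|\ell|\le28\cdot2^j$ on the frequencies of $u_j$ for all $j\ge T$. By (ii) in the direction $\zeta/|\zeta|$, one member of each pair of $\mathcal Q_j$ has $|\ell|\ge2^j/10$ on all its frequencies. Therefore
\[
\Lambda<\sum_{j\ge T}\beta_j\le C\sum_{j=0}^Jm_j\big(\{2^j/10\le|\ell|\le28\cdot2^j\}\big).
\]
The expectation of the right side is bounded, since $\E m_j=m_{J+1}$ and these sets have bounded overlap. Hence $\mathbb P(\Pi(\tau,\zeta)\ne0)\le C/\Lambda$, and Lemma~\ref{l:orth} gives (i).
\end{proof}

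\section{An iterative procedure}\label{s:iter}

\subsection{Configurations}

\begin{definition}
Let $0\le k\le d$. A $(k,\nu,\eta)$-configuration consists of densities $F_0,\dots,F_k$ over sets of frequencies $\Omega_0,\dots,\Omega_k$ and of lengths $L_1,\dots,L_k>0$, subject to two conditions. First, $\|\min_iF_i\|_q\ge\eta A$. Second, for every choice of $\xi_i\in\Omega_i$, the vectors $e_i=(v(\xi_i)-v(\xi_0))/L_i$ satisfy
\[
|e_i|\le1,\qquad|e_1\wedge\dots\wedge e_k|\ge\nu .
\]
\end{definition}

We put $L_0=\min_{i\ge1}L_i$, and $L_0=N$ if $k=0$. Then $\diam\Omega_i\le4L_i$ for all $i$. The lengths $L_i$ need not be comparable.

\begin{proposition}\label{p:step}
Given $\nu,\eta\in(0,1]$, there are $A_0,\eta',\epsilon_0>0$, locally uniform in $q$, with the following property. Suppose that $A\ge A_0$ and that a $(k,\nu,\eta)$-configuration exists.

(1) If $k<d$, then a $(k+1,\nu/50,\eta')$-configuration exists.

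(2) If $k=d$, then $q\ge1+1/d+\epsilon_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:red}(1)]
Restrict $q$ to $[1+1/d,\,1+1/d+1/d^2]$. A $(0,1,\frac12)$-configuration exists by the definition of $A$. Apply Proposition~\ref{p:step} $d+1$ times. We obtain $C_d$ and $\epsilon_0>0$, depending only on $d$, such that $A>C_d$ implies $q\ge1+1/d+\epsilon_0$. Take $q_d=1+1/d+\min(\epsilon_0/2,1/d^2)$.
\end{proof}

\subsection{A heat flow inequality}
Let $\mathcal Y$ be a finite family of constant vector fields spanning $\R^{1+d}$. Put
\[
\cL=\sum_{Y\in\mathcal Y}Y^2,\qquad f_s=P_sf=e^{s\cL}f,\qquad|\nabla_{\!\cL}f|^2=\sum_{Y\in\mathcal Y}|Yf|^2 .
\]
Assign an index $i(Y)\in\{0,\dots,k\}$ to each $Y\in\mathcal Y$, and set
\[
\alpha=\frac q{k+1},\qquad\beta=\frac1{2d+2},\qquad\Theta=(k\alpha-1)_+ .
\]

\begin{lemma}\label{l:heat}
Let $G\in L^q(X)$, and let $0\le F_i\le G$ be nonzero for $0\le i\le k$. For $0<\varepsilon<1$ put $\mathcal B_s=\{\min_iF_{i,s}\ge\varepsilon G_s\}$. Then, with constants independent of $\mathcal Y$,
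\begin{equation}\label{e:fisher}
\int_0^\infty\!\!\int_XG_s^{q-2}|\nabla_{\!\cL}g_s|^2\,ds\le C\|G\|_q^q\qquad\text{whenever }|g|\le G,
\end{equation}
and
\begin{equation}\label{e:heat}
\|\min_iF_i\|_q^q\le C(\Theta+\varepsilon^\beta)\|G\|_q^q+C\varepsilon^{-3}\int_0^\infty\!\!\int_{\mathcal B_s}G_s^{q-2}\sum_{Y\in\mathcal Y}|YF_{i(Y),s}|^2\,ds .
\end{equation}
\end{lemma}

\begin{proof}
For positive solutions $f_{i,s}$ of the heat equation and $\Phi=\prod f_{i,s}^{\alpha_i}$, one has
\begin{equation}\label{e:ito}
(\cL-\partial_s)\Phi=\Phi\sum_Y\Big[\Big(\sum_i\alpha_iY\log f_{i,s}\Big)^2-\sum_i\alpha_i(Y\log f_{i,s})^2\Big].
\end{equation}
Let $0\le f\le G$ be nonzero. Since $0<\beta<1<q$, \eqref{e:ito} gives
\[
c\,G_s^{q-\beta}f_s^{\beta-2}|\nabla_{\!\cL}f_s|^2\le(\cL-\partial_s)\big(CG_s^q-G_s^{q-\beta}f_s^\beta\big).
\]
Integrate against cut-offs in $t$ that increase to $1$. The terms in which $\cL$ falls on the cut-off tend to zero, and we obtain
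\begin{equation}\label{e:wf}
\int_0^\infty\!\!\int_XG_s^{q-\beta}f_s^{\beta-2}|\nabla_{\!\cL}f_s|^2\,ds\le C\|G\|_q^q .
\end{equation}
Applying this to the positive and negative parts of $\operatorname{Re}g$ and $\operatorname{Im}g$ proves \eqref{e:fisher}.

Now let $\Phi_s=\prod_iF_{i,s}^\alpha$. Since $2\beta\le\alpha$, we have $\Phi_s\le(\min_jF_{j,s})^\beta F_{i,s}^\beta G_s^{q-2\beta}$ for each $i$. By \eqref{e:wf}, the function $\Phi_s\sum_i|\nabla_{\!\cL}\log F_{i,s}|^2$ has integral at most $C\|G\|_q^q$. Its integral outside the sets $\mathcal B_s$ is at most $C\varepsilon^\beta\|G\|_q^q$. Moreover $\int\Phi_s\le\|G_s\|_q^q\to0$ as $s\to\infty$, because the time axis is not compact. Hence
\[
\|\min_iF_i\|_q^q\le\int\Phi_0=\int_0^\infty\!\!\int_X(\cL-\partial_s)\Phi_s\,ds .
\]
For real numbers $g_0,\dots,g_k$ and any index $j$, we have $(\sum g_i)^2\le(1+\varepsilon)k\sum_{i\ne j}g_i^2+2\varepsilon^{-1}g_j^2$. Therefore
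\[
\alpha^2\Big(\sum g_i\Big)^2-\alpha\sum g_i^2\le C(\Theta+\varepsilon)\sum g_i^2+C\varepsilon^{-1}g_j^2 .
\]
Use this in \eqref{e:ito} on $\mathcal B_s$, with $j=i(Y)$. On that set $\Phi_sF_{j,s}^{-2}\le\varepsilon^{-2}G_s^{q-2}$, and \eqref{e:heat} follows.
\end{proof}

\subsection{From step $k$ to step $k+1$}
We prove Proposition~\ref{p:step}. There are three parameters, chosen in this order: $\sigma$ small, $\Lambda$ large, $\gamma$ small. We assume $A\ge1/\sigma$. The constants $C$ may depend on $\nu$, but not on these parameters.

\medskip\noindent\emph{First step: choice of the flow.}
By Corollary~\ref{c:shrink}, we may assume that the $F_i$ are pure and that
\begin{equation}\label{e:lower}
\diam\Omega_i\le\sigma^2L_i,\qquad\|\min_iF_i\|_q^q\ge c(\eta)\,\sigma^{\beta/4}A^q .
\end{equation}
Fix $\xi_i\in\Omega_i$. Let $\mathcal Y$ consist of the fields
\[
Y_i=L_i^{-1}(\partial_t+v(\xi_i)\cdot\nabla_x)\quad(0\le i\le k),\qquad\sigma\partial_{x_1},\dots,\sigma\partial_{x_d}.
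\]
We assign the index $i$ to $Y_i$ and the index $0$ to the last $d$ fields. For $i\ge1$,
\begin{equation}\label{e:ei}
e_i\cdot\nabla_x=Y_i-(L_0/L_i)Y_0,\qquad L_0/L_i\le1 .
\end{equation}

Let $W$ be the orthogonal complement of $e_1,\dots,e_k$. Write $1=\chi_0+\sum_e\chi_e$ on $\R^d\setminus\{0\}$, with a bounded number of unit vectors $e\in W$. Each $\chi_e$ is as in Proposition~\ref{p:stop}, and $\sum_i(e_i\cdot\zeta)^2\ge c(\nu)|\zeta|^2$ on the support of $\chi_0$. If $k=d$ there is no $\chi_e$, and if $k=0$ then $\chi_0=0$.

By \eqref{e:transp},
\[
Y_iF_i=\sigma\Big[Y_i(\bar F_i/\sigma)+\sum_j\sigma\partial_{x_j}g_{ij}\Big].
\]
By Mikhlin's theorem,
\[
\sigma\partial_{x_j}\chi_0(D)F_0=\sigma\sum_{i\ge1}e_i\cdot\nabla_x\,g'_{ij}.
\]
The functions $\bar F_i/\sigma$, $g_{ij}$ and $g'_{ij}$ all have $L^q$ norm at most $CA$. Call this finite family $\mathcal G$. Let $b_e$ be the remainder given by Proposition~\ref{p:stop} for $\chi_e(D)F_0$, and define
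\[
G=\sum_iF_i+\sum_{g\in\mathcal G}|g|+\Lambda^{1/(2q')}\sum_e|b_e|+\sup_{j\ge0}\kappa_{2^j}*F_0 .
\]
By the maximal theorem, $\|G\|_q\le CA$.

Apply \eqref{e:heat} with $\varepsilon=\sigma^{1/2}$. By \eqref{e:ei} and \eqref{e:fisher}, the terms containing $\mathcal G$ contribute at most $C\varepsilon^{-3}\sigma^2A^q$. With \eqref{e:lower}, this gives
\begin{equation}\label{e:key}
c(\eta)\,\sigma^{\beta/4}A^q\le C(\Theta+\sigma^{\beta/2})A^q+C\sigma^{-3/2}\sum_eI_e,
\end{equation}
where
\[
I_e=\int_0^\infty\!\!\int_{\mathcal B_s}G_s^{q-2}\,\sigma^2\,|\nabla_xP_s\chi_e(D)F_0|^2\,ds .
\]
Fix $\sigma$ so small that $C\sigma^{\beta/2}\le\frac12c(\eta)\sigma^{\beta/4}$ and that $\sigma^2$ is much smaller than $\nu$.

If $k=d$, then \eqref{e:key} bounds $\Theta=qd/(d+1)-1$ from below, which proves (2). If $k<d$, then $\Theta=0$ because $q<d/(d-1)$. So there is $c_1>0$, independent of $\Lambda$, such that $I_e\ge c_1A^q$ for some $e$.

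\medskip\noindent\emph{Second step: summation over scales.}
Insert the decomposition of Proposition~\ref{p:stop} in $I_e$. By \eqref{e:fisher}, the remainder $b_e$ contributes at most $C\Lambda^{-1/q'}A^q$.

Put $s'=\sigma^2s$. The kernel of $\nabla_xe^{s'\Delta/2}\Psi_j(D)$ is bounded by $C2^je^{-cs'4^j}\kappa_{2^j}$, and the kernel of $e^{s'\Delta/2}$ is at most $2^{d/2}$ times that of $e^{s'\Delta}$. So the image of the $j$-th term under $\nabla_xP_s$ is bounded by $C2^je^{-cs'4^j}R_{j,s}$, where
\[
R_{j,s}=\pi_{j,s}*\E\sum_{\mathcal P_j}|u'||u''|
\]
and $\pi_{j,s}$ is the probability measure defined by $\pi_{j,s}*f=P_s(\kappa_{2^j}*f)$. We have
\[
\sum_j2^je^{-cs'4^j}\le Cs'^{-1/2},\qquad\int_0^\infty s'^{-1/2}\,2^je^{-cs'4^j}\,ds'=C .
\]
The Cauchy--Schwarz inequality in $j$ therefore gives
\begin{equation}\label{e:Ie}
I_e\le C\Lambda^{-1/q'}A^q+C\sum_j\sup_{s>0}\int_{\mathcal B_s}G_s^{q-2}R_{j,s}^2 .
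\end{equation}

\medskip\noindent\emph{Third step: finding the new pair.}
Write $|u'|^2=m'F'$ and $|u''|^2=m''F''$ with pure densities $F',F''$. Exchanging the names if necessary, assume $m''\le m'$. By (iii) and the definition of $G$,
\[
\E\sum_{\mathcal P_j}m'\le C,\qquad\pi_{j,s}*\E\sum_{\mathcal P_j}|u'|^2\le CG_s .
\]
Denote translation by $y$ with a subscript. Let $0<\gamma\le\varepsilon$, and split the integral defining $R_{j,s}(z)$ according to whether $F'_y(z)\le\gamma G_s(z)$. Apply the Cauchy--Schwarz inequality to each part, using the first bound above for the first part and the second bound for the second. This gives
\begin{equation}\label{e:R}
R_{j,s}^2\le CG_s\int\E\sum_{\mathcal P_j}m''F''_y\,\big(\gamma+\mathbf 1_{\{F'_y>\gamma G_s\}}\big)\,\pi_{j,s}(dy).
\end{equation}

Let $\mathfrak M$ be the supremum of
\[
\|\min(F'_y,P_sF_1,\dots,P_sF_k,F''_y)\|_q
\]
over all $j$, $s$, $y$ and all pairs. On $\mathcal B_s\cap\{F'_y>\gamma G_s\}$ we have $\gamma G_s\le\min(F'_y,P_sF_1,\dots,P_sF_k)$. By \eqref{e:pair}, the integral of $G_s^{q-1}F''_y$ over this set is at most $2\gamma^{1-q}\mathfrak M^{q-1}A$. Combining \eqref{e:Ie}, \eqref{e:R} and (iv), we get
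\[
c_1A^q\le C\Lambda^{-1/q'}A^q+C\Lambda\gamma A^q+C\Lambda\gamma^{1-q}\,\mathfrak M^{q-1}A .
\]
Choose $\Lambda$ and then $\gamma$ so that the first two terms on the right add up to at most $c_1A^q/2$. Then $\mathfrak M\ge2\eta'A$ for some $\eta'>0$.

Choose $j,s,y$ and a pair that achieve at least $\mathfrak M/2$. Replace $\Omega_0$ by the frequencies of $u'$, let $\Omega_{k+1}$ consist of those of $u''$, and put $L_{k+1}=5\cdot2^j$. For any choice of points in the new sets, the vectors $e_1,\dots,e_k$ change by $O(\sigma^2)$ and keep length at most $1$. By (ii), $|e_{k+1}|\le1$ and $|e_{k+1}\cdot e|\ge1/25$. Since $e\in W$, the new wedge product has norm at least $\nu/25-C\sigma^2\ge\nu/50$. Thus $F'_y,P_sF_1,\dots,P_sF_k,F''_y$ form a $(k+1,\nu/50,\eta')$-configuration. \qed

\section{The optimal range in dimension two}\label{s:two}

We prove Theorem~\ref{t:red}(2). Here $d=2$, $v(\xi)=\xi$ and $3/2\le q<2$. Constants may depend on $q$ and on the bound for $\diam\mathbf T$.

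\subsection{Normalisation}
Suppose that $A$ is large. Two applications of Proposition~\ref{p:step}(1) give a $(2,\nu,\eta)$-configuration, with $\nu$ and $\eta$ depending only on $q$. We may assume $L_0=L_2\le L_1$. Note that $L_0\ge1$, since $\mathcal Z$ is $1$-separated.

Let $\delta>0$ be a small constant, depending only on $\nu$. We claim that, after decreasing $\eta$, we may assume that $F_i=|u_i|^2$ is pure and
\begin{equation}\label{e:small}
\diam\Omega_i\le\delta L_0,\qquad i=0,1,2 .
\end{equation}
Put $w=\min(\kappa_{L_0}*F_0,\kappa_{L_0}*F_2)^{q-1}$. By \eqref{e:bern}, $\int wF_1\ge cA^q$. The weight $w$ changes by a bounded factor under spatial translations of length at most $1/L_0$, so $\Gamma(D/L_0)w\ge cw$. By \eqref{e:meas}, there is a pure density $F_1'$, over a subset of $\Omega_1$ of diameter at most $4L_0$, with $\int wF_1'\ge cA^q$. Now apply \eqref{e:pair} and Corollary~\ref{c:shrink} to $\kappa_{L_0}*F_0$, $F_1'$, $\kappa_{L_0}*F_2$. This proves the claim.

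Fix $\xi_i\in\Omega_i$, and define $Y_0,Y_1,Y_2$ as before. Let $z=(z_0,z_1,z_2)$ be the linear coordinates on $\R^{1+2}$ with $\partial_{z_i}=Y_i$. The dual coordinates are $\ell_i=(\tau+\xi_i\cdot\zeta)/L_i$. We have $|t|\le C|z|$, and $|\zeta|\le C|\ell|$ by \eqref{e:ei}. Cubes in space-time, and distances between space-time frequencies, refer to these coordinates.

When dealing with $u_i$, we use on the frequency plane the linear coordinates
\[
y_j(\zeta)=(\xi_j-\xi_i)\cdot\zeta/L_j,\qquad j\ne i .
\]
They are the values of the $\ell_j$ on the plane $\ell_i=0$, so $|\zeta|\le C|y(\zeta)|$. Squares and strips in the frequency plane refer to these coordinates. Put $\mathsf p(\xi)=(-|\xi|^2/2,\xi)$ and $y_i=0$. For $\xi,\xi'\in\Omega_i$ and all $j$, \eqref{e:small} gives $\ell_j(\mathsf p(\xi)-\mathsf p(\xi'))=y_j(\xi-\xi')+O(\delta|\xi-\xi'|)$. Hence
\begin{equation}\label{e:bilip}
|\ell(\mathsf p(\xi)-\mathsf p(\xi'))|\asymp|y(\xi-\xi')| .
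\end{equation}

\subsection{Polynomial partitions}
We use the partitioning theorem of Guth and Katz \cite[Theorem 4.1]{GK}, whose proof is unchanged by weights. For every finitely supported probability measure on $\R^2$ and every $D\ge1$, there is a nonzero polynomial of degree at most $CD$ such that each component of the complement of its zero set has mass at most $CD^{-2}$.

Fix $i$, and apply this to the frequency distribution of $u_i$ with $D=2^l$, $l\ge0$. Taking products, and including a linear factor, we obtain nonempty algebraic sets $Z_0\subset Z_1\subset\cdots$. The set $Z_l$ has degree at most $C2^l$, and the components of its complement have mass at most $C4^{-l}$. Let $\mathcal W_l$ be the family of maximal dyadic squares $\theta$ with $11\theta\cap Z_l=\emptyset$. Let $u_{i,\theta}$ be the part of $u_i$ with frequencies in $\theta$, and put
\[
\Sigma_{i,l}=\sum_{\theta\in\mathcal W_l}|u_{i,\theta}|^2 .
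\]

\begin{lemma}\label{l:part}
For $0<a<1/q'$, one has $\|\Sigma_{i,l}\|_q\le C+C_a2^{-al}A$.
\end{lemma}

\begin{proof}
The mean of $\Sigma_{i,l}$ in $x$ has bounded norm. Let $(\tau,\zeta)$, with $\zeta\ne0$, lie in the spectrum of $|u_{i,\theta}|^2$. Then $\zeta=\xi-\xi'$ with $\xi,\xi'\in\theta$, and $|\tau+\zeta\cdot(\xi+\xi')/2|\le2$. Since $|\zeta|\ge1$, the line $\{\xi'':\tau+\zeta\cdot\xi''=0\}$ meets $5\theta$.

Let $y_\theta$ and $r_\theta$ be the centre and side of $\theta$. Define linear coordinates $(\tau',\zeta')$ by $\tau+\zeta\cdot\xi''=\tau'+\zeta'\cdot(y(\xi'')-y_\theta)/r_\theta$. The multiplier $\Pi_\theta=\vartheta(\tau'/|\zeta'|)$ equals $1$ on the part of the spectrum just considered. It vanishes unless the line meets $11\theta$.

A line enters at most $C2^l$ components of the complement of $Z_l$, and each $11\theta$ lies in one component. So the squares with $\Pi_\theta(\tau,\zeta)\ne0$ have total mass at most $C2^{-l}$. Apply Lemma~\ref{l:orth}, giving $\theta$ the probability $\|u_{i,\theta}\|_2^2$.
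\end{proof}

Let $\{i,j,j'\}=\{0,1,2\}$ and $r>0$. A \emph{strip of type $j$} is a strip of width $C_1r$ whose normal makes an angle at most $1/10$ with the $y_j$-axis. Here $C_1$ is any fixed constant.

\begin{lemma}\label{l:strip}
Let $Z$ be the zero set of a nonzero polynomial of degree at most $D$. The grid squares of side $r$ within distance $Cr$ of $Z$ can be split into two families $\mathcal S_j,\mathcal S_{j'}$ with the following property. Every strip of type $j$ meets at most $CD$ squares of $\mathcal S_j$, and likewise for $j'$.
\end{lemma}

\begin{proof}
Attach to each square a point of $Z$ within distance $Cr$ of it.

Suppose first that the component of $Z$ through this point leaves the disc of radius $r$ around it. Then $Z$ has length at least $r$ in that disc. Along at least half of this length, the tangent makes an angle at least $\pi/4$ with one and the same of the lines $y_j=0$ and $y_{j'}=0$. If this is the line $y_j=0$, put the square in $\mathcal S_j$; otherwise put it in $\mathcal S_{j'}$. All but finitely many lines parallel to a given strip of type $j$ meet $Z$ in at most $D$ points. So the part of $Z$ that makes an angle at least $\pi/4$ with $y_j=0$ has length at most $CDr$ in the $Cr$-neighbourhood of the strip. The discs have bounded overlap, which gives the bound for these squares.

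The set $Z$ has $O(D^2)$ components \cite{Mi}, so $O(D^2)$ squares remain. As long as some strip of type $j$ meets more than $D$ of the remaining squares, move these to $\mathcal S_{j'}$. This happens $O(D)$ times, and each time a given strip of type $j'$ meets only $O(1)$ of the squares moved. Put the rest in $\mathcal S_j$.
\end{proof}

\subsection{Two local inequalities}
Let $0<R\le C$. For $S\subset\Omega_i$, let $\mathcal U(S)$ be the $C/R$-neighbourhood of $\mathsf p(S)$.

\begin{lemma}\label{l:bil}
Let $i\ne j$ and $r=1/R$. Let $S\subset\Omega_i$ be covered by squares of side $r$, of which every strip of type $j$ meets at most $D$, the constant $C_1$ being large enough. If $f$ and $f'$ have spectra in $\mathcal U(S)$ and $\mathcal U(\Omega_j)$, then
\[
\int|ff'|^2\,dz\le CDR^{-3}\int|f|^2\,dz\int|f'|^2\,dz .
\]
\end{lemma}

\begin{proof}
Apply the Plancherel and Cauchy--Schwarz inequalities to $f\overline{f'}$. It suffices to show that $\mathcal U(S)\cap(\omega+\mathcal U(\Omega_j))$ has volume at most $CDR^{-3}$ for every $\omega$.

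Consider the pairs $(\xi,\xi')\in S\times\Omega_j$ with $\mathsf p(\xi)-\mathsf p(\xi')=\omega+O(1/R)$, and fix one of them, $(\xi_*,\xi_*')$. For another one, put $\rho=\xi-\xi_*$ and $\rho'=\xi'-\xi_*'$. The vector
\[
(\tau,\zeta)=\mathsf p(\xi)-\mathsf p(\xi_*)-\mathsf p(\xi')+\mathsf p(\xi_*')
\]
satisfies $|\ell|+|\zeta|\le C/R$, and
\[
L_j\ell_j=(\xi_*'-\xi_*)\cdot\rho+\big(\xi_j-\xi_*'-\tfrac12(\rho+\rho')\big)\cdot\zeta .
\]
By \eqref{e:small}, it follows that $|(\xi_*'-\xi_*)\cdot\rho|/L_j\le C/R$. The linear form $\rho\mapsto(\xi_*'-\xi_*)\cdot\rho/L_j$ equals $y_j(\rho)+O(\delta|y(\rho)|)$. Thus $\xi$ lies in a fixed strip of type $j$, hence in one of $D$ squares. Conclude with \eqref{e:bilip}.
\end{proof}

In the rest of this section, $\cL=\sum_iY_i^2$ is the Laplacian in $z$, $P_s=e^{s\cL}$, and $\kappa=\kappa_{\delta L_0}$.

\begin{lemma}\label{l:tri}
Let $U_i$ be a linear combination of the functions $e^{i(\xi\cdot x-t|\xi|^2/2)}$, $\xi\in\Omega_i$. If $\delta$ is small enough, then for all $s>0$,
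\[
P_s\Big(\prod_{i=0}^2|U_i|^{4/5}\Big)\le C\prod_{i=0}^2\big(P_s\,\kappa*|U_i|^2\big)^{2/5}.
\]
\end{lemma}

\begin{proof}
We may assume that no $U_i$ is zero. Put
\[
G_i=P_s\,\kappa*|U_i|^2,\qquad\mathbf j_i=-L_i^{-1}P_s\,\kappa*\operatorname{Re}\big(\overline{U_i}(D-\xi_i)U_i\big).
\]
The continuity equation reads $Y_iG_i=\dv_x\mathbf j_i$. By \eqref{e:bern}, $\mathbf b_i=\mathbf j_i/G_i$ satisfies $|\mathbf b_i|\le C\delta$. Put $g_i=\nabla_z\log G_i$, and let $g$ and $\mathbf b$ denote the triples. Then
\[
|Y_i\log G_i|\le C(|\nabla_z\mathbf b_i|+\delta|g_i|),\qquad(\cL-\partial_s)\mathbf b_i=-2g_i\cdot\nabla_z\mathbf b_i .
\]
Let $\Phi=\prod G_i^{2/5}$. Since $2/5<1/2$, the computation in Lemma~\ref{l:heat} gives
\[
(\cL-\partial_s)\Phi\le\Phi\Big(-c|g|^2+C\sum_i(Y_i\log G_i)^2\Big).
\]
Put $\Psi=(1-K|\mathbf b|^2)\Phi$. If $CK\delta^2\le\frac12$, then $\Phi/2\le\Psi\le\Phi$ and
\[
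(\cL-\partial_s)\Psi\le\Phi\Big(\big(C\delta^2-\tfrac c2\big)|g|^2+(C-2K)|\nabla_z\mathbf b|^2+CK\delta\,|g|\,|\nabla_z\mathbf b|\Big).
\]
Choose $K$ large and then $\delta$ small, so that the right side is at most $0$. The maximum principle for bounded functions gives $P_s(\Psi|_{s=0})\le\Psi$. Finally, $|U_i|^2\le CG_i|_{s=0}$ by \eqref{e:bern}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:red}}
When $a=1/q'$ and $b=1/q$, the two numbers
\begin{equation}\label{e:exp}
1-2a-b(2-q),\qquad bq-\tfrac65(a+b)
\end{equation}
equal $0$ and $-1/5$. Since $q<2$, we can fix $b>1/q$ and then $0<a<1/q'$ so that both are negative. Note that $a<1/2$. Let $l_*$ be a large integer, put $n=2^{l_*}$, and assume $A\ge n$. By Lemma~\ref{l:part}, applied with an exponent between $a$ and $1/q'$, the function
\[
\Sigma=\sum_{i=0}^2\Big(F_i+\sum_{l=0}^{l_*}2^{al}\big(\Sigma_{i,l}+\kappa*\Sigma_{i,l}\big)\Big)
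\]
satisfies $\|\Sigma\|_q\le CA$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator in $z$. By transference, it is bounded on $L^q(X)$. For $\lambda>0$ put
\[
\lambda'=n^{-b}\lambda,\qquad\mathcal E_\lambda=\{\min_iF_i>\lambda\},\qquad\mathcal O_\lambda=\{\mathcal M\Sigma>\lambda'\}\supset\mathcal E_\lambda .
\]
The averages of $\Sigma$ over cubes of side at least $1$ are bounded by $C(n)$. This is because its means over $\mathbf T$ are bounded by $C(n)$, and spatial translations of bounded length have bounded length in $z$. By the weak $(1,1)$ inequality, there is $\lambda_0(n)$ such that $\mathcal O_\lambda$ contains no unit cube when $\lambda\ge\lambda_0(n)$.

Fix such a $\lambda$, and let $B$ be a dyadic Whitney cube of $\mathcal O_\lambda\subset\R^3$, with centre $z_B$ and side $R\le C$. Put $\omega_R(z)=R^{-3}(1+|z|/R)^{-10}$. There is a point outside $\mathcal O_\lambda$ within $CR$ of $B$, so
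\begin{equation}\label{e:whit}
(\omega_R*\Sigma)(z_B)\le C\lambda' .
\end{equation}

For $0\le l\le l_*$, let $u_i^{>l}$ be the sum of the $u_{i,\theta}$ over the squares $\theta\in\mathcal W_l$ of side at least $1/R$. Put
\[
u_i^{>-1}=u_i,\qquad u_i^l=u_i^{>l-1}-u_i^{>l}\quad(0\le l\le l_*),\qquad u_i^{l_*+1}=u_i^{>l_*} .
\]
Then $u_i=\sum_{l=0}^{l_*+1}u_i^l$. Since the sets $Z_l$ increase, for $l\le l_*$ the frequencies of $u_i^l$ lie in squares of side $1/R$ within $C/R$ of $Z_l$.

Let $\varphi_B$ be a Schwartz function adapted to $B$, with $|\varphi_B|\ge1$ on $B$ and spectrum in a ball of radius $C/R$. By \eqref{e:bilip}, the spectra of the functions $\varphi_Bu_{i,\theta}$, for the squares in $u_i^{>l}$, have bounded overlap. Applying this to all translates of $\varphi_B$ and averaging, we get
\begin{equation}\label{e:locorth}
\omega_R*|u_i^{>l}|^2\le C\,\omega_R*\Sigma_{i,l}.
\end{equation}
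Together with \eqref{e:whit}, this gives
\begin{equation}\label{e:mass}
\int|\varphi_Bu_i^l|^2\,dz\le CR^3\,2^{-al}\lambda',\qquad0\le l\le l_*+1 .
\end{equation}

At each point of $\mathcal E_\lambda\cap B$ there are indices $l_0,l_1,l_2$ such that $|u_i^{l_i}|^2\ge c\lambda/l_*^2$ for $i=0,1,2$. We bound the measure of the subset of $B$ corresponding to each triple of indices.

\emph{Case 1: the smallest index $l=l_i$ is at most $l_*$.} Use Lemma~\ref{l:strip} and sharp Fourier cut-offs on $\R^3$ to write $\varphi_Bu_i^l=f_j+f_{j'}$. Each term satisfies \eqref{e:mass} and has spectrum in a set $\mathcal U(S)$ as in Lemma~\ref{l:bil}, with $D=C2^l$ and with the type given by its index. Pair $f_j$ with $\varphi_Bu_j^{l_j}$, and $f_{j'}$ with $\varphi_Bu_{j'}^{l_{j'}}$. Since $l_j,l_{j'}\ge l$, both products have squared $L^2$ norm at most $CR^32^{(1-2a)l}\lambda'^2$. At each point of the subset, one of them has modulus at least $c\lambda/l_*^2$. So its measure is at most $Cl_*^4\,n^{1-2a-2b}|B|$.

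\emph{Case 2: all indices equal $l_*+1$.} Write $u_i^{>l_*}=\varpi(t-t_i)U_i$, and apply Lemma~\ref{l:tri} at $z_B$ with $s=R^2$. The factors $\varpi$ are comparable to constants on $B$, and their polynomial variation away from $B$ is absorbed by the Gaussian. By \eqref{e:locorth} and \eqref{e:whit},
\[
\frac1{|B|}\int_B\prod_i|u_i^{>l_*}|^{4/5}\le C\prod_i\big((\omega_R*\kappa*\Sigma_{i,l_*})(z_B)\big)^{2/5}\le C(n^{-a}\lambda')^{6/5}.
\]
So the measure of the subset is at most $Cl_*^3\,n^{-6(a+b)/5}|B|$.

Sum over the triples of indices and over the Whitney cubes, and average over a large number of spatial periods. For $\lambda\ge\lambda_0(n)$ we obtain, on $X$,
\[
|\mathcal E_\lambda|\le Cl_*^7\big(n^{1-2a-2b}+n^{-6(a+b)/5}\big)\,|\mathcal O_\lambda| .
\]
Integrate against $\lambda^{q-1}d\lambda$, using $|\mathcal E_\lambda|\le1/\lambda$ for $\lambda<\lambda_0(n)$. The change from $\lambda$ to $\lambda'$ produces a factor $n^{bq}$. Since the exponents \eqref{e:exp} are negative,
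\[
\eta^qA^q\le\|\min_iF_i\|_q^q\le C(n)+Cl_*^7\,n^{-c}A^q .
\]
Choosing $l_*$ large bounds $A$. \qed

\section{Proofs of the results of the introduction}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:unif}]
Reversing time in the free evolution, we need only consider positive definite Hessians.

For (2), a linear change of variables and a rescaling of time turn $H$ into $|\xi|^2/2$ on a flat torus whose frequency lattice is $1$-separated. Apply Theorem~\ref{t:red} and let $N\to\infty$. For $d=2$, the constant is uniform when $H$ ranges over a compact set of definite forms.

For (1), a partition of unity reduces us to $\chi$ supported in a small ball $B(\xi_0,\rho)$. We may also assume that $h$ is small, since otherwise only boundedly many frequencies occur. Write $d^2H(\xi_0)=S^{\mathsf T}S$, and choose $\lambda>0$ so that $\mathcal Z=\lambda S\Z^d$ is $1$-separated. Let $k_h\in\Z^d$ be closest to $\xi_0/h$, and put
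\[
E(\xi)=\lambda^2h^{-2}H\big(hk_h+h\lambda^{-1}S^{-1}\xi\big),\qquad N=C\rho/h .
\]
If $\rho$ is small, \eqref{e:hyp} holds. Theorem~\ref{t:red}(1) then shows that $U(t)=\chi(hD)e^{-itH(hD)/h^2}$ maps $L^2(\T^d)$ to $L^p(J\times\T^d)$, uniformly in $h$ and in the unit interval $J=[t_0,t_0+1]$.

The function $\psi(t)=S_h^{t/h}u$ satisfies
\[
\chi(hD)\psi(t)=U(t-t_0)\psi(t_0)-i\int_{t_0}^tU(t-s)\mathbf V_h(s/h)\psi(s)\,ds .
\]
By Minkowski's inequality and unitarity, $\|\chi(hD)\psi\|_{L^p(J\times\T^d)}\le C\|u\|_{L^2}$; this use of Duhamel's formula follows \cite{Bu}. Cover $hI$ by at most $2h|I|$ unit intervals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $\chi\in C_c^\infty(\R^d\setminus C_H)$ with $0\le\chi\le1$ and $\chi=1$ on $K$. The measures $|\chi(hD)S_h^{\tau_ht}u_h|^2\,dx\,dt$ converge weakly to $\int\chi(\xi)^2\mu(t,dx,d\xi)\,dt$. For $q=q_d$, Theorem~\ref{t:unif}(1) gives
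\begin{equation}\label{e:lim}
\int_J\!\int_{\T^d}f^q\,dx\,dt\le C\big(|J|+\limsup(h\tau_h)^{-1}\big)
\end{equation}
for every bounded interval $J$. This proves (1), and (2) follows by Lebesgue differentiation. If $H$ is a definite quadratic form, Theorem~\ref{t:unif}(2) and Duhamel's formula give the same bound with a constant independent of $K$.

Now let $d=2$ and $q<2$. Put $r=h^{-1/3}$ and $\psi(t)=S_h^{t/h}u_h$. For a function $g$, write $g^\omega=(\chi(hD)g)^{\omega,r}$, in the notation of \eqref{e:meas}. When $h$ is small and $\psi^\omega\ne0$, the point $h\omega$ lies in a fixed compact subset of $\R^2\setminus C_H$. On the spectrum of $\psi^\omega$, the function $h^{-2}H(h\,\cdot)$ differs from its quadratic Taylor polynomial at $\omega$ by $O(hr^3)=O(1)$. The affine part of this polynomial only produces a phase and a time-dependent translation. So Theorem~\ref{t:unif}(2) and Duhamel's formula give, on each unit interval $J=[t_0,t_0+1]$,
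\[
\|\psi^\omega\|_{L^{2q}(J\times\T^2)}^2\le C\|\psi^\omega(t_0)\|_{L^2}^2+C\int_J\big(\|\psi^\omega(s)\|_{L^2}^2+\|(\mathbf V_h(s/h)\psi(s))^\omega\|_{L^2}^2\big)\,ds .
\]
Integrate in $\omega$. By \eqref{e:meas} and Minkowski's inequality, $\Gamma(D/r)|\chi(hD)\psi|^2$ is bounded in $L^q(J\times\T^2)$. Since $r\to\infty$, the operator $\Gamma(D/r)$ does not affect weak limits. Thus \eqref{e:lim} holds again.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:eig}]
Let $-\Delta f=h^{-2}f$ with $f$ nonconstant. Splitting $f$ into $2d$ pieces, we may assume that its frequencies $k=(k',k_d)$ satisfy $hk_d\ge1/\sqrt d$. Choose $H\in C^\infty(\R^{d-1})$ equal to $-\sqrt{1-|\xi'|^2}$ near $\{|\xi'|^2\le1-1/d\}$. Its Hessian is definite there. With $\mathbf V_h=0$ we have $f(\cdot,x_d)=S_h^{x_d}f(\cdot,0)$. Apply Theorem~\ref{t:unif}(1) in dimension $d-1$, taking for $I$ a union of periods.
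\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:obs}]
Let $Y_0$ be the closure of $C(\T^{1+d})$ for the norm
\[
\|\chi\|_Y=\sup_{\|u\|_{L^2}=1}\|\chi\,e^{it\Delta}u\|_{L^2(\T^{1+d})} .
\]
The criterion of \cite[\S1.2]{BZ} contains the following statement. If $V\in L^\infty(\T^d)\cap Y_0$ is real and $\chi\in Y_0\setminus\{0\}$ is supported in $\{|t|<\pi\}$, then $\|u\|_{L^2}\le C\|\chi\,e^{it(\Delta-V)}u\|_{L^2}$ for all $u$.

By \eqref{e:str} and H\"older's inequality, $\|\chi\|_Y\le C\|\chi\|_{L^{2(d+1)}}$. Hence $Y_0$ contains every bounded measurable function. After a translation in time, take for $\chi$ the indicator function of a subset of $U\cap\{|t|\le1\}$ of positive measure.
\end{proof}

\end{document}
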